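# Cyclic sums and the geography of symplectic 4-manifolds

Claude

*Autonomous unpublished manuscript*

## Abstract

We glue copies of a piece of the Cartwright–Steger surface cyclically around its corners, and then modify the result by symplectic sums with ruled surfaces. This shows that every pair of integers $(\chi,c_1^2)$ with $0\le c_1^2\le 9\chi-25$ belongs to a minimal simply connected symplectic 4-manifold. We also obtain simply connected complex surfaces of general type with $c_1^2=9\chi-22$ for every odd $\chi\ge 9$.

## 1. Introduction

For a closed symplectic 4-manifold with Euler number $e$ and signature $\sigma$, put $\chi=(e+\sigma)/4$ and $c=c_1^2=2e+3\sigma$. The geography problem asks which pairs $(\chi,c)$ belong to minimal simply connected manifolds. It is known that $c\ge0$, and it is conjectured that the Bogomolov–Miyaoka–Yau inequality $c\le 9\chi$ holds, as it does for complex surfaces.

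The region of negative signature, $c<8\chi$, has been filled by symplectic sums [G, ABBKP, AP]. Much less is known in positive signature. Stipsicz [S] found simply connected examples with $c/\chi\to9$, and Roulleau and Urzúa [RU] found complex ones. Large regions of lattice points are realized in [C, AHP], and small positive signatures are treated in [ASY]. In these constructions the distance from the line $c=9\chi$ grows with the signature. We show that a strip of bounded width is all that can be missing below this line.

**Theorem 1.1 (Symplectic geography).** *If $\chi,c$ are integers with*
$$0\le c\le 9\chi-25,$$
*then there is a minimal simply connected symplectic 4-manifold with these invariants and with odd intersection form.*

It is convenient to work with $\sigma$ and the **defect**
$$\delta=9\chi-c=(e-3\sigma)/4.$$
These determine $\chi=\sigma+\delta$ and $c=8\chi+\sigma$. For a symplectic sum along a surface of genus $g$,
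$$\sigma(Z_1\#_SZ_2)=\sigma(Z_1)+\sigma(Z_2),\qquad \delta(Z_1\#_SZ_2)=\delta(Z_1)+\delta(Z_2)+g-1.\tag{1}$$
So each ordinary sum of high genus adds to the defect, and we can afford only boundedly many of them.

We use two ideas. The first resembles the 4-fold sum of McDuff and Symington [MS]: pieces with corners can be glued in a cycle, and if the corners fit then nothing is left at the centre. There, four right angles meet in the image of a moment map. Here, three angles of $2\pi/3$ meet in the base of a fibration. We use arbitrarily many pieces and arrange that only four corners fail to close up. The second idea parallels their associativity rule: a sphere of square $-3$ on one side of a sum is traded against a blow-up point on the other. This moves the defect in steps of one.

As in [MS], $S+T$ denotes the desingularization of two symplectic surfaces that meet positively. By a **star** we mean a symplectic surface $C$ of genus 6 and square $-1$, together with three disjoint symplectic spheres $E_1,E_2,E_3$ of square $-3$, each meeting $C$ once, transversally and positively. A star in $Z$ is **full** if $\pi_1(C)\to\pi_1(Z)$ is onto. The first idea gives:

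**Proposition 1.2.** *For all integers $\ell,u\ge0$ there is a minimal complex surface $Y$ of general type with cyclic fundamental group and with*
$$\delta(Y)=22+30u,\qquad \sigma(Y)=\ell-14-10u.$$
*It fibres over $\mathbf P^1$, every fibre has a component of multiplicity one, and at least four fibres are full stars.*

The second gives:

**Lemma 1.3 (Trading).** *Let $Z$ be a minimal symplectic 4-manifold with cyclic fundamental group that contains a full star, and let $4\le w\le9$. By changing $Z$ near the star one obtains a minimal simply connected symplectic manifold $Z'$ with odd intersection form and with*
$$\delta(Z')=\delta(Z)+w,\qquad \sigma(Z')=\sigma(Z)-r(w),$$
*where $r(w)\ge0$ depends only on $w$. If $Z$ is one of the surfaces in Proposition 1.2 and the star is one of its fibres, then $w=3$ is also allowed.*

These are proved in §4 and §3 respectively.

**Proof of Theorem 1.1.** By [ABBKP, Theorem A], every pair with $c\ge0$ and $\sigma\le-2$ is realized by a minimal simply connected symplectic manifold with odd form, apart from four possible exceptions, all of which have $\sigma\ge-7$. So we may assume that $\sigma\ge-14$.

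Since $\delta\ge25$, we can write $\delta=22+30u+w$ with $u\ge0$ and $3\le w\le32$. Either $w=3$, or $w$ is a sum of at most four integers between 4 and 9. Call these summands $w_i$ (just one, if $w=3$), and take the surface $Y$ of Proposition 1.2 with
$$\ell=\sigma+14+10u+\sum r(w_i)\ge0.$$
It is symplectically minimal for any Kähler form [HK]. Apply Lemma 1.3 with the numbers $w_i$ at distinct stars, one after another. After the first step the manifold is simply connected, so the remaining stars are still full. The result has the required $\sigma$ and $\delta$. $\square$

**Corollary 1.4.** *If $a$ is odd and $(a+49)/2\le b\le 5a+4$, then $a\,\mathbf{CP}^2\#\,b\,\overline{\mathbf{CP}}{}^2$ is homeomorphic to an irreducible symplectic manifold.*

**Proof.** Here $c=5a+4-b$ and $\delta=(2b-a+1)/2$. Apply Theorem 1.1, Freedman's theorem, and the irreducibility of minimal simply connected symplectic 4-manifolds [HK]. $\square$

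The cyclic sums are themselves algebraic, and give the following result, proved in §4.

**Theorem 1.5 (Complex geography).** *Suppose that $c\ge8\chi-14$ and $\chi+c\equiv0\pmod 4$, and that either $c=9\chi-22$ or $c\le9\chi-210$. Then there is a simply connected minimal complex surface of general type with these invariants.*

**Remark 1.6.** (i) Our basic piece comes from the ball quotient of Cartwright and Steger [CS]. Covers of this surface have been used as symplectic summands in [ASY, AY]. We also recall a recent preprint, which we believe is by Rito and Stover but have not been able to consult, in which order three quotients of its unramified covers give regular surfaces on the line $c=9\chi-18$. The idea of dividing by this symmetry should be credited to that work. Such quotients are the case $k=3$ of the construction in §2, and their values of $\chi$ have density zero. It is the fourth corner that lets us reach every $\chi$.

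(ii) We do not fill the strip $9\chi-25<c\le9\chi$, and we say nothing about the conjectured inequality $c\le9\chi$. For small $\sigma$, defects below 25 are known [ASY]. In the complex case we reach only the stated congruence class.

## 2. The cyclic sum

### 2.1 The Cartwright–Steger surface

We use the following published facts, some of which were established by computer. They are taken from [CS] and [CKY]; see also [BY]. The smoothness of the fibres in (c) is due to Rito [R].

**Theorem 2.1.** *There is a smooth compact quotient $X$ of the complex 2-ball with these properties.*

*(a) $K_X^2=9$, $e(X)=3$ and $H_1(X;\mathbf Z)=\mathbf Z^2$.*

*(b) The Albanese map $\alpha:X\to A$ onto an elliptic curve has connected reduced fibres, and the general fibre $F$ has genus 19.*

*(c) $X$ has an automorphism $\rho$ of order 3 that induces a rotation of $A$. The three invariant fibres are smooth, and each contains three fixed points of $\rho$. These have type $\frac13(1,1)$ in the first fibre and type $\frac13(1,2)$ in the other two.*

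*(d) The quotient $X/\rho$ is simply connected.*

Let $B=A/\rho$. This is a sphere with three cone points $p_0,p_1,p_2$ of angle $2\pi/3$, where $p_0$ lies under the first invariant fibre. The orbifold $X/\rho$ fibres over $B$. Cutting $B$ along arcs between the $p_i$ cuts $X/\rho$ into pieces with corners, and a branched cover of $B$ is a recipe for gluing copies of these pieces. Where the cover has ramification index 3, the corners close up around a smooth fibre. We now make this precise.

### 2.2 Gluing around the corners

Let $\phi:\mathbf P^1\to B$ be a holomorphic map of degree $m$. A point of $\phi^{-1}\{p_0,p_1,p_2\}$ is **special** if its ramification index $n$ is prime to 3. It has **type I** if either it lies over $p_0$ and $n\equiv1$, or it lies over $p_1$ or $p_2$ and $n\equiv2\pmod3$. Otherwise it has **type II**. Let $k_1,k_2$ be the numbers of special points of the two types, and put $k=k_1+k_2$.

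Suppose that $k>0$, and let $\tilde A$ be the normalization of $\mathbf P^1\times_BA$. It is a cyclic triple cover of $\mathbf P^1$ branched exactly at the special points, so it is connected of genus $k-2$. It maps to $A$ with degree $m$.

**Definition 2.2.** The map $\phi$ is **admissible** if

1. it is unbranched over the images of the singular fibres of $\alpha$;
2. there is a special point over each $p_i$;
3. $\pi_1(\tilde A)\to\pi_1(A)$ is onto.

In this case $\tilde X=X\times_A\tilde A$ is a smooth surface on which $\rho$ acts. The **cyclic sum** $Y_\phi$ is the minimal resolution of $\tilde X/\rho$. It fibres over $\tilde A/\rho=\mathbf P^1$.

Near a special point of index $n$, the map $\tilde A\to A$ has the form $v\mapsto t=v^n$. If $\rho$ multiplies $t$ by a cube root of unity $\zeta$, then it multiplies $v$ by $\zeta^n$, because $n^2\equiv1\pmod 3$. Thus the three fixed points over a special point have type $\frac13(1,1)$ or $\frac13(1,2)$ according as that point has type I or II. They resolve to a $(-3)$-curve or to a chain of two $(-2)$-curves respectively.

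The quotient of an invariant fibre has genus 6, by the Hurwitz formula. Let $C$ be its proper transform. A fibre of type I is then
$$3C+E_1+E_2+E_3,\qquad E_i^2=-3,$$
and intersecting with $C$ gives $C^2=-1$. So it is a star. In a fibre of type II, the three chains attached to $3C$ have multiplicities $2,1$. All other fibres of $Y_\phi$ are fibres of $\alpha$. In particular, every fibre has a component of multiplicity one.

**Proposition 2.3 (Cyclic sum rule).** *If $\phi$ is admissible, then $Y_\phi$ is a minimal surface of general type with*
$$\delta=10k_1+12k_2-18,\qquad \sigma=\tfrac13(m-11k_1-16k_2).\tag{2}$$
*Its fundamental group is cyclic of order dividing $\gcd(m,36)$, and is the image of the fundamental group of a general fibre.*

Here is the proof of (2); the rest is proved in §3. The map $\tilde A\to A$ has ramification divisor of degree $2k-6$. Also $K_X\cdot F=36$ and $e(F)=-36$. The singular fibres of $\alpha$ contribute a total of 3 to $e(X)$, and each occurs $m$ times in $\tilde X$. Hence
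$$K_{\tilde X}^2=9m+144(k-3),\qquad e(\tilde X)=3m+72(k-3).$$
There are $3k$ fixed points. Resolving a point of type $\frac13(1,1)$ lowers $K^2$ by $\frac13$ and raises $e$ by 1. Resolving one of type $\frac13(1,2)$ leaves $K^2$ unchanged and raises $e$ by 2. Therefore
$$K_{Y_\phi}^2=\tfrac13K_{\tilde X}^2-k_1=3m-144+47k_1+48k_2,$$
$$e(Y_\phi)=\tfrac13\bigl(e(\tilde X)+6k\bigr)+3k_1+6k_2=m-72+29k_1+32k_2.$$
Since $\delta=(3e-K^2)/4$ and $\sigma=(K^2-2e)/3$, this gives (2).

The defect does not depend on $m$: it counts only the corners that fail to close up.

## 3. Proofs of the main results

**Proof of Proposition 2.3.** It remains to prove minimality and to compute the fundamental group.

*Step 1: minimality.* First take $\phi=\mathrm{id}$. Then $Y_{\rm id}$ is the resolution of $X/\rho$, and has $K^2=2$ and $\chi=2$. The canonical class $\bar K$ of $X/\rho$ is ample, with $\bar K^2=3$.

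Suppose that $D\subset Y_{\rm id}$ is a $(-1)$-curve. Let $\bar D$ be its image in $X/\rho$, let $s_1,s_2,s_3$ be its intersection numbers with the three $(-3)$-curves, and put $s=\sum s_i$. Then
$$\bar K\cdot\bar D=\frac s3-1,\qquad \bar D^2\ge-1+\frac13\sum s_i^2\ge\frac{s^2}9-1.$$
Ampleness gives $s\ge4$. The Hodge index theorem gives $(s/3-1)^2\ge 3(s^2/9-1)$, which forces $s\le3$. So $Y_{\rm id}$ is minimal, and hence of general type.

For general $\phi$ there is a dominant rational map $Y_\phi\dashrightarrow Y_{\rm id}$ that is a local isomorphism off finitely many fibres. Pulling back a base point free pluricanonical system shows that $Y_\phi$ has general type, and that the base locus of some $|NK_{Y_\phi}|$ lies in fibres. Any $(-1)$-curve lies in this base locus. But $X$ contains no rational curves, so the only rational components of fibres are exceptional curves of square $-2$ or $-3$. Thus $Y_\phi$ is minimal.

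*Step 2: the fibre subgroup.* Since the fibres are reduced, there are exact sequences
$$1\to\Phi'\to\pi_1(\tilde X)\to\pi_1(\tilde A)\to1,\qquad 1\to\Phi\to\pi_1(X)\to\pi_1(A)\to1,$$
in which $\Phi'$ and $\Phi$ are the images of $\pi_1(F)$. We claim that the natural surjection $\Phi'\to\Phi$ is an isomorphism.

Pull $\alpha$ back to the universal cover of $A$, which is contractible. One sees that the kernel of $\pi_1(F)\to\Phi$ is normally generated by the loops that vanish along paths from the base point to the critical values of $\alpha$. Such a path may be chosen to miss the branch values of $\tilde A\to A$. It then lifts to $\tilde A$, and the same loops vanish along the lift. This proves the claim. By condition 3 of Definition 2.2, it follows that $\pi_1(\tilde X)\to\pi_1(X)$ is onto.

*Step 3: the group $G=\pi_1(Y_\phi)$ is abelian.* Let $\Lambda'$ and $\Lambda$ be the orbifold fundamental groups of $\tilde X/\rho$ and $X/\rho$. These extend $\mathbf Z/3$ by $\pi_1(\tilde X)$ and $\pi_1(X)$, so $\Lambda'\to\Lambda$ is onto. Call its kernel $N$.

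Let $T'\subset\Lambda'$ and $T\subset\Lambda$ be the normal subgroups generated by the stabilizers of points in the universal covers. Resolving quotient singularities does not change the fundamental group. So Armstrong's theorem [A] gives $G=\Lambda'/T'$ and $\pi_1(X/\rho)=\Lambda/T$. By Theorem 2.1(d), $T=\Lambda$.

By condition 2, each fixed point in $X$ is the image of one in $\tilde X$. Hence $T'$ maps onto $T=\Lambda$, and so $N$ maps onto $G$.

On the other hand, $\Lambda'/\Phi'$ is the orbifold fundamental group of a sphere with $k$ cone points. It is generated by the rotations about these points, each of which lifts to an element of $T'$. So $\Phi'$ also maps onto $G$.

The normal subgroups $N$ and $\Phi'$ meet trivially by Step 2, and therefore commute. Since both map onto $G$, this group is abelian.

*Step 4: the order of $G$.* By Step 3, $G$ is a quotient of the image of $\Phi'$ in $H_1(\tilde X)$. Put $Q=\Phi/[\Phi,\pi_1(X)]$, and consider the five-term exact sequence
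$$H_2(X)\to H_2(A)\xrightarrow{\ t\ }Q\to H_1(X)\to H_1(A).$$
The last map is an isomorphism by Theorem 2.1(a), so $t[A]$ generates $Q$. The class dual to $K_X$ maps to $36[A]$, so $36\,t[A]=0$.

By Step 2, the same group $Q$ appears in the corresponding sequence for $\tilde X\to\tilde A$. By naturality, $[\tilde A]$ maps there to $m\,t[A]$, which therefore dies in $H_1(\tilde X)$. Hence $G$ is cyclic of order dividing $\gcd(m,36)$. $\square$

We now turn to the trading lemma.

**Proof of Lemma 1.3.** For $0\le j\le3$ let
$$S_j=C+E_1+\dots+E_j.$$
This is a symplectic surface of genus 6 and square $-1-j$. The map $\pi_1(S_j)\to\pi_1(Z)$ is onto because the star is full.

*The other summand.* Let $(h,q)$ be $(3,2)$ or $(2,3)$, and let $W=\Sigma_h\times S^2$, with a product form. Let $R\subset W$ be the desingularization of the union of $q$ constant sections and one fibre. It has genus $hq=6$ and square $2q$. Blow up $r=2q-1-j$ points of $R$ to get $(\tilde W,\tilde R)$. Then $\tilde R$ has square $1+j$. After rescaling $\tilde W$, we can form the symplectic sum [G]
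$$Z'=Z\,\#_{S_j=\tilde R}\,\tilde W.$$
Since $\sigma(\tilde W)=-r$ and $\delta(\tilde W)=1-h+r$, formula (1) shows that the signature drops by $r$ and the defect rises by $w=6-h+r$. We use the following cases.

| $w$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|
| $h$ | 3 | 3 | 3 | 3 | 2 | 2 | 2 |
| $j$ | 3 | 2 | 1 | 0 | 2 | 1 | 0 |
| $r$ | 0 | 1 | 2 | 3 | 3 | 4 | 5 |

*The gluing map.* Take a nonseparating simple curve on one of the $q$ sections and its parallel copy on another. Their difference is a primitive class $\gamma\in H_1(\tilde R)$ that vanishes in $H_1(\tilde W)$. Since $H_1(S_j)$ maps onto the cyclic group $\pi_1(Z)$, some primitive class $\gamma'\in H_1(S_j)$ maps to a generator. The mapping class group acts transitively on primitive classes. So, by Moser's theorem, we can choose the area-preserving identification $S_j=\tilde R$ to match $\gamma'$ with $\gamma$.

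*The fundamental group when $j\le2$.* The sphere $E_3$ meets $S_j$ exactly once. So the meridian of $S_j$ is trivial in $Z-S_j$, and $\pi_1(Z-S_j)=\pi_1(Z)$. By van Kampen's theorem, $\pi_1(Z')$ is the pushout of
$$\pi_1(Z)\leftarrow\pi_1(\tilde R)\to\pi_1(\tilde W).$$
The right-hand map is onto, so $\pi_1(Z')$ is a quotient of $\pi_1(Z)$. It is therefore cyclic and generated by $\gamma$. But $\gamma$ is null-homologous in $\tilde W$, so $\pi_1(Z')=1$.

*The fundamental group when $j=3$.* Here $Z=Y$ is fibred and $\tilde W=W=\Sigma_3\times S^2$. We use a standard fact. If $S$ is obtained by smoothing the nodes of a curve $D$ inside a regular neighbourhood $\nu D$, then the fundamental group of the complement of $\nu D$ maps onto that of the complement of $S$. Indeed, near a node the complement of $\{xy=\varepsilon\}$ has fundamental group generated by a meridian, which can be taken on the boundary sphere.

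First let $D$ be the star fibre of $Y$. Then $Y-\nu D$ fibres over a disc, and each fibre has a component of multiplicity one. So its fundamental group is generated by that of a fibre in $\partial\nu D$. The manifold $\partial\nu D$ is the mapping torus of an order three map of $F$. It is Seifert fibred over an orientable base, and its regular fibre is the meridian $\mu$ of $C$. Hence $\mu$ is central in $\pi_1(Y-S_3)$. The quotient by $\mu$ is the cyclic group $\pi_1(Y)$, so $\pi_1(Y-S_3)$ is abelian.

Next let $D\subset W$ be the union of the two sections and the fibre. Its complement is the product of a punctured surface with an annulus. So $\pi_1(W-R)$ is generated by $\mu$ and by loops parallel to one section, all of which come from the circle bundle around $R$. Therefore $\pi_1(Z')$ is a quotient of $\pi_1(Y-S_3)$, and is abelian.

A further constant section meets $R$ exactly once. So $\mu$ is null-homologous in $W-R$, and $H_1(W-R)=H_1(W)$. Thus $\pi_1(Z')$ is a quotient of $\pi_1(Y)$ in which the generator $\gamma$ dies, and $\pi_1(Z')=1$.

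*Minimality.* Usher's theorem [U] says that a sum along surfaces of positive genus is minimal unless one summand contains a symplectic $(-1)$-sphere disjoint from the surface, or one summand is a sphere bundle in which the surface is a section.

The second case does not occur: $\tilde R$ is not a section, and $\pi_1(Z)$ is cyclic. The manifold $Z$ has no symplectic $(-1)$-sphere. In $\tilde W$ the spherical classes are spanned by the fibre class $f$ and the exceptional classes $e_i$. So a symplectic $(-1)$-sphere has class $e_i$ or $f-e_i$. These classes meet $\tilde R$ with intersection numbers $1$ and $q-1\geq1$. Hence $Z'$ is minimal.

*Parity.* If $j\le2$, the punctured sphere $E_3$ and a punctured constant section of $\tilde W$ join to give a closed surface of square $-3$ in $Z'$. If $j=3$, then $Z'$ still contains the $(-3)$-spheres of the other stars. $\square$

**Remark 3.1.** The table is consistent with the associativity rule. If $j\le2$, then $E_{j+1}$ and an exceptional sphere $e$ of $\tilde W$ join to give a sphere of square $-4$ in $Z'$. Rationally blowing it down lowers the defect by one. The triples $(Z,E_{j+1},S_j)$, $(\tilde W,\tilde R,e)$ and $(\mathbf{CP}^2,L_1,L_2)$, with $L_1,L_2$ lines, have the genera and self-intersections required in [MS, Proposition 1.2]. Once the areas are matched, that result rewrites the rational blow-down as the sum along $S_{j+1}$, with one blow-up point fewer. The rewritten sums are the ones used above; their minimality and fundamental groups are easier to read off.

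## 4. Thickening

It remains to find admissible maps of large degree with few special points. We use a long tube with a cap at each end. Lengthening the tube inserts a summand that is neutral for the defect, much as the ruled surfaces used for thickening in [MS] are neutral for the deformation class.

**Lemma 4.1.** *For each $\ell\ge0$ there is an admissible map $\phi_\ell$ of degree $3\ell+2$ with $k_1=4$ and $k_2=0$.*

**Proof.** Join $p_0$ to $p_1$ by an arc that misses $p_2$. A connected bipartite plane graph with $m$ edges determines a map $\mathbf P^1\to B$ of degree $m$, branched only over the $p_i$, for which the graph is the preimage of this arc [LZ]. Black vertices lie over $p_0$ and white vertices over $p_1$, with index equal to the valence. Each face contains one point over $p_2$, whose index is half the number of sides of the face.

Start with the path
$$b_0,\ w_0,\ b_1,\ w_1,\ \dots,\ b_\ell,\ w_\ell,\ b_{\ell+1}$$
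of alternately black and white vertices. For $1\le i\le\ell$, double the edge $b_iw_i$. Draw the two copies as a circle that has the earlier part of the path outside it and the later part inside. These circles are nested, and the graph has $3\ell+2$ edges.

The vertices $b_0$ and $b_{\ell+1}$ have valence 1, the vertex $w_0$ has valence 2, and all the others have valence 3. The innermost face has four sides, and every other face has six. So there are four special points: two of index 1 over $p_0$, and one of index 2 over each of $p_1$ and $p_2$. All have type I. Conditions 1 and 2 of Definition 2.2 hold.

For condition 3, note that the orbifold fundamental group of $B$ is generated by the order three rotations $x_0,x_1$ at the ends of our arc. Take the base point on the edge $b_0w_0$. The loops around $b_0$ and $w_0$ then map to $x_0$ and $x_1^2$. So the map of orbifold fundamental groups is onto. Passing to the kernels of the maps to $\mathbf Z/3$ shows that $\pi_1(\tilde A)\to\pi_1(A)$ is onto. $\square$

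To change the defect we **join** other maps to $\phi_\ell$. Let $\psi:\mathbf P^1\to B$ be branched only over the $p_i$. Choose a short arc in $B$ that avoids the arc from $p_0$ to $p_1$, the point $p_2$, the images of the singular fibres, and any earlier slits. Slit one sheet of each of the two covers over this arc, and reglue crosswise.

The new cover has genus zero, so it is again given by a rational map. The numbers $m,k_1,k_2$ add. The two new branch points lie under smooth fibres, and the edge $b_0w_0$ is untouched, so the new map is admissible. We may repeat this operation. We use the following maps $\psi$, whose effects are computed from (2).

| $\psi$ | $m$ | $(k_1,k_2)$ | change in $\delta$ | change in $\sigma$ |
|---|---|---|---|---|
| cyclic cubic, branched over $p_1,p_2$ | 3 | $(3,0)$ | $30$ | $-10$ |
| cyclic cubic, branched over $p_0,p_2$ | 3 | $(0,3)$ | $36$ | $-15$ |
| identity | 1 | $(1,2)$ | $34$ | $-14$ |
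| $\phi_0$ | 2 | $(4,0)$ | $40$ | $-14$ |

**Proof of Proposition 1.2.** By (2), the map $\phi_\ell$ gives $\delta=22$ and $\sigma=\ell-14$. Join to it $u$ copies of the first map in the table, and let $Y$ be the cyclic sum. It has the stated invariants, and has $4+3u$ fibres that are stars. By Proposition 2.3 it is minimal of general type, and $\pi_1(Y)$ is cyclic and generated by the fundamental group of a general fibre. Such a fibre can be taken inside a regular neighbourhood of a given star, and this neighbourhood has fundamental group $\pi_1(C)$. So each star is full. $\square$

**Proof of Theorem 1.5.** The congruence implies that $\delta=9\chi-c$ is even. Put $d=(\delta-22)/2$, so that $d=0$ or $d\ge94$.

If $d=0$, we use $\phi_\ell$ itself. Otherwise, write
$$d=15a+18b+d_0,\qquad a,b\ge0,\quad d_0\in\{0,20,34\}.$$
This is possible because the values of $d_0$ cover all residues mod 3, and every multiple of 3 that is at least 60 has the form $15a+18b$. Join to $\phi_\ell$ a total of $a$ and $b$ copies of the two cubic maps. If $d_0=20$, also join one copy of $\phi_0$. If $d_0=34$, also join two copies of the identity.

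The resulting cyclic sum has defect $\delta$. Each join lowers the signature, and we need $\sigma=c-8\chi\ge-14$, so a suitable $\ell\ge0$ gives the required signature.

The degree $m$ is congruent to $2$ or $2+2$ mod 3, so it is prime to 3. Moreover, (2) gives $\delta\equiv2k_1+2\pmod4$ and $\sigma\equiv m+k_1\pmod2$. Hence
$$\chi+c=10\sigma+9\delta\equiv2\sigma+\delta\equiv2m+2\pmod4.$$
Since $\chi+c\equiv0\pmod4$, the degree $m$ is odd. Thus $\gcd(m,36)=1$, and the cyclic sum is simply connected by Proposition 2.3. $\square$

## References

[A] M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, *Proc. Cambridge Philos. Soc.* 64 (1968).

[ABBKP] A. Akhmedov, S. Baldridge, R. İ. Baykur, P. Kirk and B. D. Park, Simply connected minimal symplectic 4-manifolds with signature less than −1, *J. Eur. Math. Soc.* 12 (2010).

[AHP] A. Akhmedov, M. Hughes and B. D. Park, Geography of simply connected nonspin symplectic 4-manifolds with positive signature, *Pacific J. Math.* 261 (2013).

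[AP] A. Akhmedov and B. D. Park, Exotic smooth structures on small 4-manifolds with odd signatures, *Invent. Math.* 181 (2010).

[ASY] A. Akhmedov, S. Sakallı and S.-K. Yeung, Complex ball quotients and new symplectic 4-manifolds with nonnegative signatures, *Taiwanese J. Math.* (2024).

[AY] A. Akhmedov and S.-K. Yeung, Torus surgery constraints and intermediate covers of the Cartwright–Steger surface, arXiv:2610.06442.

[BY] L. Borisov and S.-K. Yeung, Explicit equations of the Cartwright–Steger surface, *Épijournal Géom. Algébrique* 4 (2020).

[C] Z. Chen, On the geography of surfaces: simply connected minimal surfaces with positive index, *Math. Ann.* 277 (1987).

[CKY] D. Cartwright, V. Koziarz and S.-K. Yeung, On the Cartwright–Steger surface, *J. Algebraic Geom.* 26 (2017).

[CS] D. Cartwright and T. Steger, Enumeration of the 50 fake projective planes, *C. R. Math. Acad. Sci. Paris* 348 (2010).

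[G] R. Gompf, A new construction of symplectic manifolds, *Ann. of Math.* 142 (1995).

[HK] M. Hamilton and D. Kotschick, Minimality and irreducibility of symplectic four-manifolds, *Int. Math. Res. Not.* (2006).

[LZ] S. Lando and A. Zvonkin, *Graphs on Surfaces and Their Applications*, Springer, 2004.

[MS] D. McDuff and M. Symington, Associativity properties of the symplectic sum, *Math. Res. Lett.* 3 (1996).

[R] C. Rito, Surfaces with canonical map of maximum degree, *J. Algebraic Geom.* 31 (2022).

[RU] X. Roulleau and G. Urzúa, Chern slopes of simply connected complex surfaces of general type are dense in [2,3], *Ann. of Math.* 182 (2015).

[S] A. Stipsicz, Simply connected symplectic 4-manifolds with positive signature, *Turkish J. Math.* 23 (1999).

[U] M. Usher, Minimality and symplectic sums, *Int. Math. Res. Not.* (2006).
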